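\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tx}{\tilde{x}}

\begin{document}

\title{Logarithmic resolution of foliations fails in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A foliation is formally logarithmically smooth if at every point it is logarithmically smooth for some formal normal crossings divisor. In codimension one these are the pre-simple singularities. We show that every foliation in dimension at most three has a formally logarithmically smooth orbifold model, and that this fails in every higher dimension and every codimension at least three. The counterexample is a polynomial vector field in four variables which is already log canonical, and no weighted blow-up, alteration or other proper surjective holomorphic map repairs it. In dimension five, allowing arbitrarily singular formal divisors does not help.
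\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A singular foliation can rarely be made smooth by blowing up, so \emph{resolution of singularities of foliations} begins with a choice of final forms. For varieties and morphisms in characteristic zero the right choice is logarithmic smoothness \cite{AK}. Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW} pursue the same goal for foliations. They note that the Euler field $(x+y)\partial_x+y^2\partial_y$ is logarithmically smooth only for a divergent divisor, so formal divisors must be allowed. With this allowance, logarithmic resolution is known for:
\begin{enumerate}
\item foliations on surfaces, by Seidenberg \cite{Sei};
\item codimension one foliations on threefolds, by Cano \cite{Can}, and their pullbacks in any dimension, by Belotto da Silva and Spicer \cite{BS}; and
\item rationally or Darboux totally integrable foliations \cite{ABTW}.
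\end{enumerate}
In codimension one the resulting class is exactly that of \emph{pre-simple} singularities \cite[Section 1.3]{BS}. It is therefore the natural candidate for extending the theorems of Seidenberg and Cano to higher codimension, where the right class of final forms has been unclear, see \cite[Section 2]{CS}.

We show that this candidate works up to dimension three, and fails from dimension four on.

\subsection{Formally logarithmically smooth foliations}
We work over $\CC$. An \emph{orbifold} is a smooth separated Deligne--Mumford stack, algebraic or analytic, with trivial generic stabilizer. Local notions are read on \'etale charts. A \emph{foliation} $\cF$ is a saturated involutive subsheaf of the sheaf of derivations $\cD_X$, and pullbacks of foliations are always saturated.

\begin{definition}[Formal logarithmic smoothness]\label{def:fls}
Let $p\in X$ and $R=\widehat{\cO}_{X,p}$. The foliation $\cF$ is \emph{formally logarithmically smooth} at $p$ if there are coordinates $h_1,\dots,h_n$ of $R$ and an integer $0\le s\le n$ such that $(R\cdot\cF)\cap\cD^{\log}$ is a direct summand of
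\[
\cD^{\log}=\bigoplus_{i\le s}R\,h_i\partial_{h_i}\ \oplus\ \bigoplus_{i>s}R\,\partial_{h_i}.
\]
\end{definition}

The divisor $h_1\cdots h_s=0$ is chosen separately at each point. It need not converge, be invariant, or contain any exceptional divisor.

\subsection{Main results: existence and non-existence of logarithmic resolution}

\begin{theorem}[Logarithmic resolution in dimension three]\label{thm:three}
Let $\cF$ be a foliation on a smooth projective variety $X$ of dimension at most three. There is a proper birational morphism $X'\to X$ from an orbifold on which the pullback of $\cF$ is everywhere formally logarithmically smooth.
\end{theorem}

The case not listed above is that of foliations by curves on threefolds. It is a short deduction from the theorem of McQuillan and Panazzolo \cite{MP}, and we include it to show that the next result is sharp. For $c\in\CC$ consider the vector field on $\Aff^4$
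\begin{equation}\label{eq:four}
v_c=z^2\partial_z+(y_1+zy_2)\,\partial_{y_1}+(y_2+zw_1y_1+cz^2)\,\partial_{y_2}+cz^2y_1\,\partial_{w_1}.
\end{equation}
Its singular locus is the $w_1$-axis, along which its linear part has the eigenvalue $1$. So it is log canonical everywhere \cite[Fact I.ii.4]{MP}.

\begin{theorem}[Failure of logarithmic resolution]\label{thm:four}
The following holds for every $c$ outside a meagre subset of $\CC$. Let $3\le q<n$. Let $\cF$ be the codimension $q$ foliation on $\Aff^4\times\Aff^{n-4}$ generated by $v_c$ and by $n-q-1$ coordinate vector fields of $\Aff^{n-4}$.
\begin{enumerate}
\item Let $U$ be a connected Euclidean neighborhood of the origin, and $\varphi:Y\to U$ a proper surjective holomorphic map from a connected orbifold. Then there is a point of $Y$ at which $\varphi^*\cF$ is not formally logarithmically smooth.
\item Let $n=4$. There is a discrete valuation $\nu$ of $\CC(\Aff^4)$ such that $\cF$ is not formally logarithmically smooth at the center of $\nu$ on any smooth variety birational to $\Aff^4$.
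\end{enumerate}
\end{theorem}

Part (1) covers weighted blow-ups, root stacks, alterations and maps with positive dimensional fibers, whether algebraic or analytic. Part (2) says that even local uniformization fails.

\subsection{Singular divisors}
If $\theta$ is a vector field, $f\neq0$ and $\theta(f)=\lambda f$, we call $\lambda$ the \emph{cofactor} of $f$. A singular point of a foliation by curves is formally logarithmically smooth exactly when some \emph{smooth} formal hypersurface has an invertible cofactor (Lemma \ref{lem:rankone}). One might hope to save logarithmic resolution by admitting divisors with worse singularities than normal crossings. This fails one dimension higher. Consider on $\Aff^5$ the log canonical vector field
\begin{equation}\label{eq:five}
v_c'=z^2\partial_z+(y_1+zy_2)\,\partial_{y_1}+(y_2+zw_2y_1+cz^2)\,\partial_{y_2}+cz^2y_1\,\partial_{w_1}+zw_1\,\partial_{w_2}.
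\end{equation}

\begin{theorem}[No formal divisor carries a residue]\label{thm:five}
The following holds for every $c$ outside a meagre subset of $\CC$. Let $\cF$ be generated by $v'_c$, and let $\varphi:Y\to U$ be as in Theorem \ref{thm:four}(1), with $\dim Y=5$. There is a point $p\in Y$ where a local generator $\theta$ of $\varphi^*\cF$ vanishes, and where
\[
0\ne f\in\widehat{\cO}_{Y,p},\quad \theta(f)=\lambda f\qquad\Longrightarrow\qquad \lambda(p)=0.
\]
\end{theorem}

\begin{remark}[What is not proved]
These theorems rule out a class of final forms. They do not prove or disprove the existence of log canonical models in higher dimension. They also leave open logarithmic resolution in codimensions one and two beyond dimension three. The good values of $c$ come from Baire's theorem, and we do not exhibit one.
\end{remark}

\subsection{Main methods of the proof}

\subsubsection{A separatrix that blow-ups cannot reach}
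The closest earlier result is the example of Sanz and Sancho, see \cite[Section 1.4]{Pan} and \cite{CRS,RR}. It is a nilpotent singularity in dimension three which persists under smooth blow-ups, because it follows a divergent separatrix. We borrow this idea. Their singularity disappears once a square root of the exceptional divisor is taken, and so it is no obstruction on orbifolds.

Our vector fields have a formal separatrix $\gamma$ which lies on no analytic hypersurface (Theorem \ref{thm:dense}). Every modification is then an isomorphism at the generic point of $\gamma$. We prove the necessary divergence by the method of polynomial families of Ilyashenko \cite{Ily} and P\'erez-Marco \cite{PM}.

\subsubsection{A singularity hidden in the normal form}
Along $\gamma$ both vector fields have the formal normal form
\[
z^2\partial_z+S+zN,\qquad S=y_1\partial_{y_1}+y_2\partial_{y_2},
\]
where $N$ is a nonlinear vector field in the transverse variables, with nilpotent linear part. The term $S$ makes the foliation log canonical whatever $N$ is. But the invariant formal subvarieties through $\gamma$ are governed by $N$ (Lemma \ref{lem:ideals}), and no modification changes $N$. For \eqref{eq:four}, a smooth invariant hypersurface with invertible cofactor would need a square root of a \emph{divergent} hypersurface. For \eqref{eq:five}, any invariant hypersurface with invertible cofactor would solve the Airy equation by quadratures.

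\subsubsection{Irregularity forces a hypersurface}
The conormal bundle of the foliation has an irregular singularity along $\gamma$. We show in Section \ref{sec:obstruction} that on a logarithmically smooth model, of any dimension, this irregularity must come from a component of the divisor which contains the arc. Such a component is a hypersurface of the forbidden kind.

\subsection{Structure of the paper}
Section \ref{sec:prelim} treats foliations by curves and the lifting of arcs. Section \ref{sec:normal} gives the normal form and its invariant ideals. Section \ref{sec:dense} proves that the separatrix is transcendental, and Section \ref{sec:obstruction} derives the obstruction. Section \ref{sec:three} deals with threefolds. The main results are assembled in Section \ref{sec:main}.

\section{Foliations and formal arcs}\label{sec:prelim}

\subsection{Foliations by curves}
A \emph{coordinate} of a regular local ring is an element of $\fm\smallsetminus\fm^2$.

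\begin{lemma}[Criterion in rank one]\label{lem:rankone}
Let $\theta$ generate a foliation by curves $\cF$ at $p$, and let $R=\widehat{\cO}_{X,p}$. The following are equivalent:
\begin{enumerate}
\item $\cF$ is formally logarithmically smooth at $p$;
\item some $\xi\in R\theta$ is nonzero at $p$, or has an invertible cofactor on some coordinate $h\in R$;
\item the same holds with $\xi=\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A generator of a rank one summand of $\cD^{\log}$ has an invertible coefficient, so (1) implies (2). Assume (2) with $\xi=b\theta$, and suppose $\theta(p)=0$. Then $b\,\theta(h)$ is a coordinate and $\theta(h)$ is not a unit, so $b$ is a unit. This gives (3). If (3) holds, take $s=0$, or $s=1$ and $h_1=h$. Then $\theta$ is part of a basis of $\cD^{\log}$.
\end{proof}

\begin{lemma}[Blowing up a point]\label{lem:point}
If a foliation by curves is formally logarithmically smooth at $p$, then so is its pullback at every point of the exceptional divisor of the blow-up of $p$.
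\end{lemma}

\begin{proof}
Let $\varepsilon$ be a local equation of the exceptional divisor. If $\theta(p)\neq0$, choose coordinates with $\theta=\partial_{x_1}$. Then $\varepsilon\theta$ lifts. It has cofactor $1$ on $\varepsilon=x_1$ in the first chart, and it vanishes nowhere in the other charts.

Otherwise $\theta$ lifts and is tangent to $\varepsilon=0$. Let $h$ be as in Lemma \ref{lem:rankone}(3), and write $h=\varepsilon h'$, where $h'$ is a coordinate or a unit. Cofactors add, so $\varepsilon$ or $h'$ has an invertible cofactor. If a unit has an invertible cofactor, then the vector field does not vanish. In all cases Lemma \ref{lem:rankone}(2) holds.
\end{proof}

\subsection{Lifting of arcs}
An \emph{arc} centered at $p$ is a local homomorphism $\widehat{\cO}_p\to\CC[[t]]$. It is \emph{smooth} if it is surjective. Given $\varphi:Y\to U$ and an arc $\gamma$ in $U$, a \emph{submersive lift} of $\gamma$ is an arc $\tilde\gamma$ in a chart of $Y$ such that $\varphi\circ\tilde\gamma(t)=\gamma(t^e)$ for some $e\geq1$, and $\tilde\gamma^*d\varphi$ is surjective over $\CC((t))$.

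\begin{lemma}[Existence of submersive lifts]\label{lem:lift}
Let $\varphi:Y\to U$ be as in Theorem \ref{thm:four}(1). There is a holomorphic function $f\neq0$ on a polydisc around the origin such that every smooth arc $\gamma$ in this polydisc with $f\circ\gamma\ne0$ has a submersive lift.
\end{lemma}

\begin{proof}
Let $\overline Y$ be the coarse space of $Y$, and replace $U$ by a small polydisc. By Hironaka's flattening theorem \cite{Hir}, there is a finite sequence of blow-ups $U'\to U$ with nowhere dense centers such that the strict transform $\overline Y{}'\to U'$ is flat. This map is proper with dense image, hence surjective. By the theorems of Remmert and Sard, the images of the centers and the critical values of $\varphi$ form a nowhere dense analytic subset of $U$. Choose $f\neq0$ vanishing on it.

An arc $\gamma$ as in the statement lifts to a smooth arc in $U'$. Choose a point of $\overline Y{}'$ over its center, and divide the complete local ring there by the ideal of the arc. The quotient is flat over $\CC[[t]]$, so it has a one-dimensional quotient domain in which $t\ne0$. The normalization of this domain is $\CC[[t^{1/e}]]$, which gives a lift to $\overline Y$. A chart of $Y$ is finite and surjective over an open subset of $\overline Y$, so after a further ramification we get a lift $\tilde\gamma$ to the chart.

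By the Nullstellensatz, a power of $f\circ\varphi$ lies in the ideal of maximal minors of $d\varphi$. So one of these minors is nonzero along $\tilde\gamma$.
\end{proof}

\section{The normal form and its invariant ideals}\label{sec:normal}

\subsection{The normal form}
Write $x=(y_1,y_2,w)$, with $w=(w_1,\dots,w_l)$, and let $m=l+2$. Set
\[
S=y_1\partial_{y_1}+y_2\partial_{y_2},\qquad G=\partial_{y_2}+y_1\partial_{w_1}.
\]
We consider two cases:
\begin{align*}
\text{(A)}\qquad N&=y_2\partial_{y_1}+w_1y_1\partial_{y_2}, && l\ge1;\\
\text{(B)}\qquad N&=y_2\partial_{y_1}+w_2y_1\partial_{y_2}+w_1\partial_{w_2}, && l=2.
\end{align*}
In both, $N$ vanishes at the origin, has nilpotent linear part and zero divergence, and commutes with $S$. Put
\[
v^0=z^2\partial_z+S+zN,\qquad v=v^0+cz^2G.
\]
Thus $v=v_c$ in case (A), where $w_2,\dots,w_l$ are inert, and $v=v_c'$ in case (B).

For the moment let $c$ be an indeterminate. Let $\cA=\CC[[z,cz,x]]$ be the ring of series in $z,x$ in which the coefficient of each $z^kx^\alpha$ is a polynomial in $c$ of degree at most $k$.

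\begin{lemma}[Normal coordinates]\label{lem:normal}
There are $\tx_1,\dots,\tx_m\in\cA$, equal to $x_1,\dots,x_m$ when $z=0$ or $c=0$, such that $v$ has the expression $v^0$ in the coordinates $(z,\tx)$.
\end{lemma}

\begin{proof}
Let $T=\bigoplus\CC[[x]]\partial_{x_i}$. Suppose that for some $k\ge2$ we have
\[
v-v^0\in z\cA T,\qquad v=v^0+z^k\rho+O(z^{k+1}),\quad \rho\in T[c].
\]
Then $\rho$ has degree at most $k-1$ in $c$. This is the situation at the start, with $k=2$.

The operator $\operatorname{ad}S$ is diagonal on monomial vector fields, so $\rho=\rho_0+[S,\xi_1]$ with $[S,\rho_0]=0$. The operator $\operatorname{ad}N$ commutes with $\operatorname{ad}S$ and is nilpotent on each $T/(x)^jT$. Hence $\rho_0=(k-1)\xi_0+[N,\xi_0]$ with $[S,\xi_0]=0$. We choose $\xi_0,\xi_1$ to depend linearly on $\rho$, and set $\eta=z^{k-1}\xi_0+z^k\xi_1\in\cA T$. Then
\[
[v^0,\eta]=z^k\rho+O(z^{k+1}),\qquad [v^0,\eta]\in z\cA T.
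\]
All other brackets in $e^\eta ve^{-\eta}=v+[\eta,v]+\cdots$ lie in $z\cA T$ and are $O(z^{2k-1})$. So $e^\eta ve^{-\eta}$ satisfies the hypothesis with $k+1$ in place of $k$. The automorphisms $e^\eta$ are the identity modulo $z^{k-1}$, so their product converges. They are the identity when $c=0$.
\end{proof}

For a fixed $c\in\CC$, the \emph{separatrix} $\gamma$ is the smooth arc $\tx=0$, parametrized by $z$.

\subsection{Invariant ideals}
In the rest of this section we use normal coordinates and write them as $x$. Let $K=\CC((t))$ with $z=t^e$, and let
\[
\delta=v^0/z=z\partial_z+z^{-1}S+N
\]
act on $K[[x]]$. It preserves the maximal ideal $\fm=(x)$. We shall often use that
\begin{equation}\label{eq:logder}
z\partial_z(g)/g\in\CC[[t]]\qquad\text{for every } g\in K^\times .
\end{equation}

\begin{definition}[Darboux elements]
A \emph{Darboux element of weight $d$} is a nonzero $f\in\CC[[w]][y_1,y_2]$, homogeneous of degree $d$ in $y$, such that $N(f)\in\CC[[w]]\,f$.
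\end{definition}

\begin{lemma}[Invariant ideals are constant]\label{lem:ideals}
Let $I\subset K[[x]]$ be a $\delta$-invariant ideal, and $I_0=I\cap\CC[[x]]$.
\begin{enumerate}
\item The ideal $I_0$ generates $I$, and is invariant under $S$ and $N$. A series $\sum_{k\geq0} z^kf_k(x)$ lies in $I$ if and only if every $f_k$ lies in $I_0$.
\item If $I=(g)\neq0$, then $I$ is generated by a Darboux element. If its weight is $d$, then the class of $\delta(g)/g$ modulo $\fm$ lies in $d/z+\CC[[t]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\CC[x]/(x)^j$, and let $W\subset K\otimes V$ be the image of $I$. We show that $W$ is defined over $\CC$. Let $P\in K\otimes\bigwedge^{\dim W}V$ be its Pl\"ucker vector, so that $\delta P=aP$ with $a\in K$. On this exterior power $S$ is diagonalizable and $N$ is nilpotent.

Let $P_d\ne0$ be the component of $P$ on which $S$ acts by $d$. It also satisfies $\delta P_d=aP_d$. Take $k$ maximal with $N^kP_d\neq0$, and let $b\in K$ be a nonzero coefficient of $N^kP_d$. Then
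\[
a=d/z+z\partial_z(b)/b .
\]
By \eqref{eq:logder} this determines $d$, so $P=P_d$. After dividing $P$ by $b$ we have $(z\partial_z+N)P=0$. On the coefficient of $t^i$ this operator acts as $i/e+N$, which is invertible for $i\ne0$. So $P$ is constant.

Thus $W=K\otimes W_j$ with $W_j\subset V$. For $f\in W_j$ we have $z^{-1}Sf+Nf\in W$, so $Sf$ and $Nf$ lie in $W_j$. The maps $W_{j+1}\to W_j$ are surjective and ideals of $K[[x]]$ are closed. Hence $I_0=\varprojlim W_j$, and (1) follows.

Being $S$-invariant, $I_0$ is generated by elements homogeneous in $y$. If $I=(g)$, one of them, say $f$, generates $I$ by Nakayama's lemma. By faithful flatness it also generates $I_0$. So $N(f)=\lambda f$, and $\lambda\in\CC[[w]]$ by homogeneity. Write $g=uf$ with $u$ a unit. Then $\delta(g)/g=\delta(u)/u+d/z+\lambda$, and (2) follows from \eqref{eq:logder}.
\end{proof}

\begin{proposition}[Darboux elements of positive weight]\label{prop:darboux}\hfill
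\begin{enumerate}
\item In case (A), every irreducible Darboux element of positive weight is a unit times $Q=y_2^2-w_1y_1^2$. In particular, a Darboux element which is a coordinate has weight zero.
\item In case (B), every Darboux element has weight zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $f$ be irreducible of weight $d\geq1$. It is not a multiple of $y_1$, because $N(y_1)=y_2$. So $f=y_1^d\,p(r)$, where $r=y_2/y_1$ and $p$ has degree $d$. Since $N(r)=w_1-r^2$ and $N(y_1)=ry_1$, the polynomial $p$ divides $(w_1-r^2)\,\partial_rp$. Every root of $p$ is therefore a square root of $w_1$. As $w_1$ is not a square in the fraction field of $\CC[[w]]$, we get that $Q$ divides $f$. Finally, a coordinate is irreducible, and $Q$ is not a coordinate.

(2) Suppose that $N(f)=\lambda f$, with $f$ of weight $d\ge1$. Give $y_1,y_2,w_2,w_1$ the degrees $0,1,2,3$. Then $N$ is homogeneous of degree $1$. The part $f_0$ of $f$ of lowest degree is a polynomial. Comparing lowest terms gives $\lambda(0)=0$. No monomial in $w$ has degree $1$, so $N(f_0)=0$.

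Set $w_1=1$. By homogeneity $f_0$ stays nonzero, and it takes the form $y_1^d\,p(w_2,r)$ with
\[
d\,r\,p+\partial_{w_2}p+(w_2-r^2)\,\partial_rp=0 .
\]
Since $d\ge1$, the polynomial $p$ involves $r$. Any root $r=\rho(w_2)$ of $p$ is an algebraic function with $\rho'+\rho^2=w_2$. Then $\exp\int\rho$ solves the Airy equation $y''=w_2y$. But by a classical theorem this equation has no nonzero Liouvillian solution \cite[Chapter VI]{Kap}.
\end{proof}

\begin{lemma}[Invariant primes]\label{lem:primes}
In case (A) with $l=1$, the nonzero primes of $\CC[[x]]$ invariant under $S$ and $N$ are
\[
(y_1,y_2),\quad (Q),\quad (w_1),\quad (w_1,y_2),\quad (w_1,y_1,y_2).
\]
In case (B) they are $(y_1,y_2)$, $(w_1)$, and the ideals $(w_1)+\fq$, where $\fq$ is in the list above with $w_2$ in place of $w_1$.
\end{lemma}

\begin{proof}
Such a prime $\fp$ is generated by a homogeneous prime $\fp_0$ of $\CC[[w]][y]$.

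Suppose that $w_1\notin\fp$. Then $\fp\cap\CC[[w]]=0$. This is clear in case (A). In case (B) the prime $\fp\cap\CC[[w]]$ is invariant under $\partial_{w_2}$. If it were nonzero it would contain a series not divisible by $w_1$, and some derivative of that series is a unit. So $\fp_0$ is either $(y_1,y_2)$ or generated by an irreducible Darboux element of positive weight, and Proposition \ref{prop:darboux} applies.

If $w_1\in\fp$, reduce modulo $w_1$. Case (B) becomes case (A). Case (A) becomes $N=y_2\partial_{y_1}$, whose homogeneous invariant primes are $0$, $(y_2)$ and $(y_1,y_2)$.
\end{proof}

\section{Transcendence of the separatrix}\label{sec:dense}

In this section $l=1$ in case (A), and we again distinguish $x$ from $\tx$.

\subsection{Divergence of the invariant submanifolds}
Let $x_I$ be a set of variables generating one of the primes in Lemma \ref{lem:primes}, and let $x_J$ be the remaining variables. Then $V_I=\{\tx_I=0\}$ is a $v$-invariant formal submanifold. By the implicit function theorem it is a graph
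\[
x_i=\psi_i(c;z,x_J),\quad i\in I,\qquad \psi_i\in\CC[[z,cz,x_J]],\qquad \psi_i|_{c=0}=0 .
\]

\begin{lemma}[Generic divergence]\label{lem:diverge}
The set of $c\in\CC$ for which $V_I$ is convergent is meagre.
\end{lemma}

\begin{proof}
If $V_I$ converges then so do the $\psi_i$. So $c$ lies in one of the closed sets $C_M$, $M\in\mathbb N$, on which the coefficient of each $z^kx_J^\alpha$ in each $\psi_i$ is bounded by $M^{k+|\alpha|+1}$. It suffices to show that no $C_M$ contains a disc.

Suppose that one does. By the Cauchy estimates there is a constant $L$ such that a polynomial of degree at most $k$, bounded by $1$ on this disc, has derivative at most $L^k$ at $c=0$. Hence the series $\dot\psi_i=\partial_c\psi_i|_{c=0}$ converge.

The function $v(x_i-\psi_i)$ vanishes on the graph. Differentiating this identity at $c=0$ gives, on $x_I=0$,
\begin{equation}\label{eq:variation}
v^0(\dot\psi_i)=\sum_{j\in I}\frac{\partial\, v^0(x_i)}{\partial x_j}\,\dot\psi_j+z^2G(x_i).
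\end{equation}

If $y_2$ is among the $x_I$, take $x_i=y_2$ and restrict \eqref{eq:variation} to the $z$-axis. The restriction $a(z)$ of $\dot\psi_i$ satisfies $z^2a'=a+z^2$. So $a=-\sum_{k\ge2}(k-1)!\,z^k$, which diverges.

Otherwise, by Lemma \ref{lem:primes}, the set $x_I$ contains $w_1$ and neither $y_1$ nor $y_2$. For $x_i=w_1$, equation \eqref{eq:variation} reads $v^0(\dot\psi_i)=z^2y_1$. The coefficient $a(z)$ of the monomial $y_1$ in $\dot\psi_i$ then satisfies $z^2a'+a=z^2$. So $a=\sum_{k\ge2}(-1)^k(k-1)!\,z^k$, which diverges as well.
\end{proof}

\subsection{The separatrix lies on no hypersurface}

\begin{theorem}[Analytic density]\label{thm:dense}
For $c$ outside a meagre set, no nonzero $f\in\CC\{z,x\}$ vanishes on $\gamma$.
\end{theorem}

\begin{proof}
Choose $c$ such that the finitely many $V_I$ all diverge. The convergent series vanishing on $\gamma$ form a $v$-invariant prime $\fp$. Suppose $\fp\ne0$. The completion of an analytic local domain is a domain \cite[\S\S44--45]{Nag}. So $\widehat\fp=\fp\,\CC[[z,\tx]]$ is a nonzero $v$-invariant prime, contained in $(\tx)$.

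The ring $\CC((z))[[\tx]]$ is the completion of the localization of $\CC[[z,\tx]]$ at $(\tx)$. Hence $\widehat\fp$ is the contraction of its extension to this ring. By Lemma \ref{lem:ideals}(1), $\widehat\fp$ is generated by one of the primes of Lemma \ref{lem:primes}, written in the variables $\tx$.

If this prime is generated by variables, then some $V_I$ converges. Otherwise it is $(y_2^2-w_1y_1^2)$ or $(w_1,\,y_2^2-w_2y_1^2)$, with reduced singular locus given by $(y_1,y_2)$ or $(w_1,y_1,y_2)$ respectively. The reduced singular locus of the analytic germ $V(\fp)$ is analytic, and its formation commutes with completion. So again some $V_I$ converges, a contradiction.
\end{proof}

\section{The obstruction along a lift of the separatrix}\label{sec:obstruction}

In this section $c$ is arbitrary, and so is $l$ in case (A). We write $x$ for the normal coordinates. Let $\varphi:(Y,p)\to(\CC^{m+1},0)$ be a holomorphic map from a germ of an $n$-dimensional manifold, and assume that $\gamma$ has a submersive lift $\tilde\gamma$ centered at $p$. Let $R=\widehat{\cO}_{Y,p}$, with its module of continuous differentials $\Omega_R$, and let $\cG$ be the completion at $p$ of the pullback of the foliation generated by $v$. We write $z$ and $x$ also for their pullbacks to $R$.

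\subsection{The generic point of the arc}
Let $\fq\subset R$ be the ideal of $\tilde\gamma$. After reparametrizing, we may assume that the normalization of $R/\fq$ is $\CC[[t]]$, with $z=t^e$. Let $(B,\fm)$ be the completion of $R_\fq$. It is a regular local ring of dimension $n-1$, with residue field $K=\CC((t))$. A bar denotes reduction modulo $\fm$. Note that
\[
\bar f\in\CC[[t]]\quad\text{and}\quad \bar f(0)=f(p)\qquad\text{for } f\in R.
\]

The ring $B$ contains $\CC((z))$, and so it contains $K$ by Hensel's lemma. In the exact sequence
\[
\fm/\fm^2\to\Omega_R\otimes_R K\to K\,dz\to0
\]
the dimensions are $n-1$, $n$ and $1$, so the first map is injective. Since the lift is submersive, $x_1,\dots,x_m$ are independent in $\fm/\fm^2$. Complete them in any way to a regular system of parameters $(x,u)$. Then $B=K[[x,u]]$, and $dz,dx,du$ form a basis of $\Omega_R\otimes B$.

Let $\omega$ be the $m$-form obtained by pulling back $\iota_v(dz\wedge dx_1\wedge\dots\wedge dx_m)$ to $R$ and dividing by the greatest common divisor of its coefficients. Then $\cG=\{\xi:\iota_\xi\omega=0\}$. Over $B$ we have
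\[
\omega=b\cdot\iota_\delta\Big(\frac{dz}{z}\wedge dx_1\wedge\dots\wedge dx_m\Big),\qquad b\in B^\times .
\]
By flatness, $\cG\otimes B$ is free with basis $\delta$ and the $\partial_{u_j}$.

The next lemma expresses the irregularity of Bott's connection on the determinant of the conormal bundle.

\begin{lemma}[Irregularity]\label{lem:tau}
There is a $B$-linear map $\tau:\cG\otimes B\to B$ with $\tau(\cG)\subset R$ and $\overline{\tau(\delta)}\in 2/z+\CC[[t]]$.
\end{lemma}

\begin{proof}
The divergence of $\delta$ for the form $\frac{dz}{z}\wedge dx_1\wedge\dots\wedge dx_m$ is $2/z$. Hence
\[
\iota_\delta\, d\omega=\Big(\frac2z+\frac{\delta(b)}{b}\Big)\,\omega,\qquad \iota_{\partial_{u_j}}d\omega=\frac{\partial_{u_j}(b)}{b}\,\omega .
\]
So we can define $\tau$ by $\iota_\xi\,d\omega=\tau(\xi)\,\omega$, and the claim on $\tau(\delta)$ follows from \eqref{eq:logder}. For $\xi\in\cG$ the form $\iota_\xi\, d\omega$ has coefficients in $R$. The coefficients of $\omega$ are coprime in the factorial ring $R$, so $\tau(\xi)\in R$.
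\end{proof}

\subsection{Normal crossings divisors}

\begin{proposition}[Obstruction in case (A)]\label{prop:A}
In case (A), the pullback foliation is not formally logarithmically smooth at $p$.
\end{proposition}

\begin{proof}
Suppose that $\cG^{\log}=\cG\cap\cD^{\log}$ is a direct summand of $\cD^{\log}$, for some $h_1,\dots,h_n$ and $s$ as in Definition \ref{def:fls}. It is free of rank $n-m$. The coefficients of a field $\xi\in\cD^{\log}\otimes B$ are
\[
\xi_i=\xi(h_i)/h_i\quad (i\le s),\qquad \xi_i=\xi(h_i)\quad (i>s).
\]
Let $H=\{i\le s: h_i\in\fq\}$. The $h_i$ with $i\in H$ are independent in $\fm/\fm^2$, because their differentials are. Choose a maximal $H_1\subset H$ such that $x_1,\dots,x_m$ and the $h_i$, $i\in H_1$, are independent in $\fm/\fm^2$. Take these $h_i$ as the first parameters $u_1,\dots,u_k$. By maximality,
\begin{equation}\label{eq:span}
h_i\in\sum_{j\le m} Kx_j+\sum_{j\le k}Ku_j+\fm^2\qquad\text{for all } i\in H.
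\end{equation}

\smallskip\noindent
{\sc Step 1: The logarithmic fields at the generic point.}
Let $\cG'$ be the free $B$-module with basis $\delta$, the $u_j\partial_{u_j}$ for $j\le k$, and the $\partial_{u_j}$ for $j>k$. It contains $\cG^{\log}\otimes B$ and has the same rank. We claim that they are equal.

Let $\xi\in(\cG^{\log}\otimes B)\cap\fm\cG'$. Then $\xi(B)\subset\fm$, so $\xi_i\in\fm$ for $i\notin H$. Moreover $\xi$ sends each $x_j$, each $u_j$ with $j\le k$, and $\fm^2$ into $\fm^2$. By \eqref{eq:span}, $\xi(h_i)\in\fm^2$ for $i\in H$, so $\xi_i\in\fm$ for these $i$ too. As $\cG^{\log}$ is a direct summand, $\xi\in\fm(\cG^{\log}\otimes B)$. So the inclusion is injective modulo $\fm$, hence bijective modulo $\fm$. The claim follows from Nakayama's lemma.

\smallskip\noindent
{\sc Step 2: The coefficients of $\delta$ have no poles along the arc.}
By Step 1, $\delta\in\cG^{\log}\otimes B$. We claim that $\bar\delta_i\in\CC[[t]]$ for all $i$.

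We have $\overline{\delta(h_i)}=z\partial_z\bar h_i$. This proves the claim for $i>s$, and by \eqref{eq:logder} for $i\le s$ with $i\notin H$. For $i\in H_1$ we have $\delta_i=0$.

Let $i\in H\smallsetminus H_1$. By Step 1 the ideal $h_iB$ is invariant under $\cG'$. Since $h_i$ is prime to $u_1,\dots,u_k$, the ideal is invariant under every $\partial_{u_j}$. In particular $\partial_{u_j}h_i\in\fm$, so the linear part of $h_i$ involves only $x$. Thus $g=h_i|_{u=0}$ is a coordinate of $K[[x]]$, and $\delta(g)=(\delta_i|_{u=0})\,g$. By Lemma \ref{lem:ideals}(2), the ideal $(g)$ is generated by a Darboux element. This element is a coordinate, so it has weight zero by Proposition \ref{prop:darboux}(1). The same lemma now gives $\bar\delta_i\in\CC[[t]]$.

\smallskip\noindent
{\sc Step 3: The contradiction.}
By Step 2, the class of $\delta$ in $\cG^{\log}\otimes K$ lies in $\cD^{\log}\otimes\CC[[t]]$. As $\cG^{\log}$ is a direct summand, the class lies in $\cG^{\log}\otimes\CC[[t]]$. So
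\[
\delta\equiv\sum_j a_j\theta_j \pmod{\fm\cG'},\qquad a_j\in\CC[[t]],\quad\theta_j\in\cG .
\]
Then $\overline{\tau(\delta)}=\sum a_j\overline{\tau(\theta_j)}$ lies in $\CC[[t]]$, contradicting Lemma \ref{lem:tau}.
\end{proof}

\subsection{Arbitrary divisors}

\begin{proposition}[Obstruction in case (B)]\label{prop:B}
In case (B), assume $n=5$ and let $\theta$ generate $\cG$. Then $\theta(p)=0$. If $0\ne f\in R$ and $\theta(f)=\lambda f$, then $\lambda(p)=0$.
\end{proposition}

\begin{proof}
Here $B=K[[x]]$ and $\theta=a\delta$ with $a\in B^\times$. We have $\bar a\,\overline{\tau(\delta)}=\overline{\tau(\theta)}\in\CC[[t]]$, so $\bar a\in z\,\CC[[t]]$ by Lemma \ref{lem:tau}. For any $g\in R$, the series $\overline{\theta(g)}=\bar a\,z\partial_z\bar g$ therefore vanishes at $t=0$. So $\theta(p)=0$.

The ideal $fB$ is nonzero and $\delta$-invariant. By Lemma \ref{lem:ideals}(2) and Proposition \ref{prop:darboux}(2), the class of $\delta(f)/f$ lies in $\CC[[t]]$. Hence $\bar\lambda\in\bar a\,\CC[[t]]$, and $\lambda(p)=0$.
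\end{proof}

\section{Foliations by curves on threefolds}\label{sec:three}

Call a foliation by curves \emph{elementary} if its local generators have non-nilpotent linear part wherever they vanish.

\subsection{The exceptional eigenvalues}
Let $\theta$ be a vector field of $R=\CC[[x_1,x_2,x_3]]$ vanishing at the origin. By the Jordan decomposition \cite{Mar}, we may choose the coordinates so that its semisimple part is $\sum\lambda_ix_i\partial_{x_i}$. Then $\theta$ preserves each eigenspace $R_\lambda\subset R$ of the semisimple part.

\begin{lemma}[Invariant surfaces]\label{lem:eigen}
Suppose that the $\lambda_i$ are not all zero, and are not $(\lambda,\lambda,0)$ up to order. Then some coordinate of $R$ has an invertible cofactor.
\end{lemma}

\begin{proof}
Suppose first that some $\lambda_i$ is not a combination of the other two with nonnegative integer coefficients. Then $\lambda_i\ne0$ and $R_{\lambda_i}\subset(x_i)$, so $x_i$ has an invertible cofactor. This covers the cases of one nonzero eigenvalue, and of two distinct nonzero eigenvalues.

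Now let all three be nonzero. If they lie in an open half-plane $\{\ell>0\}$, with $\ell$ a real linear form, choose an eigenvalue $\lambda$ with $\ell(\lambda)$ minimal. Then $R_\lambda$ consists of linear forms, and any eigenvector of $\theta$ in it will do.

If they lie in no open half-plane, the first case applies. Indeed, otherwise any two of them generate the same real cone as all three. Then no two lie in an open half-plane, so any two have opposite directions. This is impossible for three vectors.
\end{proof}

\subsection{Removing the remaining points}

\begin{proposition}[From elementary to logarithmic]\label{prop:three}
Let $\cF$ be an elementary foliation by curves on an algebraic orbifold $X$ of dimension three. After blowing up finitely many points and taking a root stack along the exceptional divisor, $\cF$ is everywhere formally logarithmically smooth.
\end{proposition}

\begin{proof}
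Call a point \emph{bad} if $\cF$ is not formally logarithmically smooth there. By Lemmas \ref{lem:rankone} and \ref{lem:eigen}, a bad point is singular, with eigenvalues $(\lambda,\lambda,0)$. In suitable coordinates $R_0=\CC[[z]]$ and $R_\lambda=R_0y_1\oplus R_0y_2$, so that
\[
\theta=a(z)\,\partial_z+\sum_{i,j}A_{ij}(z)\,y_j\,\partial_{y_i},\qquad a\in z^2\CC[[z]],
\]
and $\lambda$ is the only eigenvalue of $A(0)$. The space $M=R_\lambda\otimes\CC((z))$ has no $\theta$-invariant line. Indeed, a generator of the intersection of such a line with $R_\lambda$ would be a coordinate whose cofactor has the value $\lambda$.

There are finitely many bad points. If $a\neq0$, the point is an isolated singularity. If $a=0$, the singular locus is a smooth curve near the point, and $A$ is the algebraic endomorphism which $\theta$ induces on its conormal bundle. Since $M$ has no invariant line, the discriminant of $A$ has an isolated zero at the point.

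There is an $e\ge1$ such that, for each bad point, $M\otimes\CC((z^{1/e}))$ has an invariant line. For $a=0$ this is Puiseux's theorem. For $a\ne0$ it is the theorem of Hukuhara and Turrittin that every differential module over $\CC((z))$ has a rank one submodule over a finite extension \cite[Chapter 3]{vdPS}.

Blow up the bad points and take the $e$-th root stack along the exceptional divisor $E$. The field $\theta$ lifts and is tangent to $E$. On $E$ it vanishes only at the eigendirections of its linear part. At those with eigenvalue $\lambda$, the equation of the reduced exceptional divisor has a cofactor with value $\lambda/e$. One point remains over each bad point. It has formal coordinates $t=z^{1/e}$ and $y_i'=y_i/z$, in which
\[
\theta=\frac{a(z)}{ez}\,t\partial_t+\sum_{i,j}A_{ij}(z)\,y'_j\,\partial_{y'_i}-\frac{a(z)}{z}\sum_i y_i'\partial_{y_i'} .
\]
Intersect the invariant line with $\CC[[t]]y_1'\oplus\CC[[t]]y_2'$. A generator of the intersection is a coordinate whose cofactor has the value $\lambda$. By Lemma \ref{lem:rankone} no bad point is left.
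\end{proof}

\section{Main results}\label{sec:main}

\subsection{Resolution in dimension at most three}

\begin{proof}[Proof of Theorem \ref{thm:three}]
There is nothing to prove if $\cF$ has rank or codimension zero.

In codimension one, the theorems of Seidenberg \cite{Sei} and Cano \cite{Can} give a sequence of blow-ups after which all singularities are simple. At such a point the foliation is defined in formal coordinates by one of the forms
\[
\sum_{i\le s}\lambda_i\frac{dx_i}{x_i},\qquad\quad \sum_{i\le k}p_i\frac{dx_i}{x_i}+\psi(x_1^{p_1}\cdots x_k^{p_k})\sum_{2\le i\le s}\lambda_i\frac{dx_i}{x_i}.
\]
In the first the $\lambda_i$ are nonzero. In the second $1\le k\le s$, the $p_i$ are positive integers, and $\psi(0)=0$. Each is a logarithmic form with an invertible coefficient, so its kernel is a direct summand of $\cD^{\log}$; compare \cite[Section 1.3]{BS}.

For a foliation by curves on a threefold, McQuillan and Panazzolo \cite{MP} give a proper birational morphism from an orbifold on which the foliation is log canonical, equivalently elementary \cite[Fact I.ii.4]{MP}. We conclude by Proposition \ref{prop:three}.
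\end{proof}

\subsection{Failure in higher dimension}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Take $c$ as in Theorem \ref{thm:dense}, for case (A) with $l=1$, and let $\gamma$ be the separatrix in $\Aff^4$.

(1) Let $f$ be the function given by Lemma \ref{lem:lift}. Choose a small $b\in\CC^{n-4}$ with $f(\,\cdot\,,b)\not\equiv0$. By Theorem \ref{thm:dense}, $f$ does not vanish on the arc $\gamma\times\{b\}$. So this arc has a submersive lift, centered at some $p\in Y$.

Translate $b$ to the origin, and forget the $n-q-1$ coordinates whose vector fields lie in $\cF$. This defines a projection to $\Aff^{q+1}$. The foliation $\cF$ is the pullback under it of the foliation of case (A) with $l=q-2$. The normal coordinates for $l=1$, together with the inert variables, are normal coordinates there. Our arc is a submersive lift of the corresponding separatrix. By Proposition \ref{prop:A}, $\varphi^*\cF$ is not formally logarithmically smooth at $p$.

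(2) By Theorem \ref{thm:dense}, restriction to $\gamma$ embeds $\CC(\Aff^4)$ in $\CC((z))$. Let $\nu$ be the induced valuation. Suppose that $\nu$ has a center $p$ on a smooth model $Y$, and that $\cF$ is formally logarithmically smooth at $p$. The embedding defines an arc $\tilde\gamma$ centered at $p$, on which no nonzero rational function vanishes.

Blow up the successive centers of $\tilde\gamma$. By Lemma \ref{lem:point}, the foliation stays formally logarithmically smooth there. After finitely many steps, any given nonzero rational function becomes a unit times a power of the equation of the last exceptional divisor. The functions $z,y_1,y_2,w_1$ have positive valuation, so we may assume that they are regular and vanish at $p$. They define a morphism $(Y,p)\to(\Aff^4,0)$. Its Jacobian is a nonzero rational function, so $\tilde\gamma$ is a submersive lift of $\gamma$. This contradicts Proposition \ref{prop:A}.
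\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Take $c$ as in Theorem \ref{thm:dense}, for case (B). By Lemma \ref{lem:lift} the separatrix has a submersive lift to $Y$. Proposition \ref{prop:B} applies at its center.
\end{proof}

\end{document}
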